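\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\begin{center}
{\large GRAVITATIONAL ANOMALIES AND THE CONVERSE\\ OF BOTT'S VANISHING THEOREM}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The cyclic cocycles describing gravitational anomalies in dimension $n$ come from the Pontrjagin ring truncated above degree $2n$. We prove that this ring injects into the cohomology of Haefliger's classifying space for every $n$, so that Bott's vanishing theorem is sharp in all codimensions. For odd $n$ the Gelfand-Fuchs characteristic map is also injective in degree $2n+1$. All these classes are detected by crossed products with finitely generated groups of diffeomorphisms.
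\end{abstract}

\noindent{\bf MSC:} 57R32, 57R20, 19D55, 81T50\\
\noindent{\bf Keywords:} Gelfand-Fuchs cohomology, foliations, cyclic cohomology.

\section{Introduction}

In \cite{P} Perrot interpreted the gravitational anomaly as an index pairing for a crossed product $C_c^\infty(M)\rtimes\Gamma$, where $M=S^1\times X$ has odd dimension $n$ and $\Gamma$ is a discrete group of loops of diffeomorphisms of $X$. By the theorem of Connes-Moscovici \cite{CM}, made explicit in \cite{PR}, the cyclic cocycle involved comes from the Pontrjagin ring $\rr[p_1,p_2,\dots]_{trunc}$, truncated above degree $2n$, through the characteristic map
\begin{equation}\label{char}
H^*(WSO_n)\to H^*(M_\Gamma),\qquad M_\Gamma=M\times_\Gamma E\Gamma .
\end{equation}
One therefore wants to know which classes survive under this map. The case studied in \cite{P} is that of $p_1$ for $n=3$.

The universal form of the question concerns Haefliger's classifying space $\Bc_n$ of smooth codimension $n$ foliations, usually written $B\Gamma_n$. Bott \cite{Bo} showed that its Pontrjagin ring vanishes above degree $2n$. Thurston's connectivity theorem \cite{T2} shows that there is no relation up to degree $n+2$. Between these bounds only partial results were known \cite[\S2]{Hu2}. The absence of relations up to degree $2n$ is a classical conjecture \cite[Problem 14.5]{Hu1}, see also \cite{Na,NY}. It would follow from the Haefliger-Thurston connectivity conjecture.

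Here we prove it for all $n$: {\it the kernel of $H^*(BO_n;\rr)\to H^*(\Bc_n;\rr)$ consists exactly of the classes of degree $>2n$} (Theorem 2). For odd $n$ we also show that all secondary classes of degree $2n+1$ are linearly independent (Theorem 3). Hence (\ref{char}) can be injective in all degrees $\le 2n+1$ (Theorem 4). We do not settle injectivity in higher degrees, nor the secondary classes for even $n$.

Both results rest on the construction, for odd $m$, of a foliated $SL_2(\rr)$-bundle in codimension $m-1$ whose Euler class satisfies $e^m\neq0$ (Theorem 1). For $m=1$ these are Milnor's flat bundles \cite{Mi}. The idea of playing the rotation group against $SL_2(\rr)$ goes back to Thurston \cite{T1}. Our passage to secondary classes extends the residue construction of Heitsch \cite{He}, which uses flat bundles and detects part of these classes.

Section 2 introduces the classifying spaces, together with versions allowing conical singularities. In section 3 we remove the singularities one at a time and obtain Theorem 1. Section 4 draws the consequences for Gelfand-Fuchs classes and crossed products.

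\section{Classifying spaces}

Homology has rational coefficients, and the relative homology of a map is that of its mapping cone. We regard \'etale groupoids, not necessarily Hausdorff, as stacks. Passing to classifying spaces is functorial for diagrams commuting up to coherent isomorphism. It takes open covers to homotopy colimits and locally trivial bundles to fibrations \cite{No,Ca}.

\subsection{The characteristic map}

Give $c_i$ weight $i$ and degree $2i$. The characteristic classes of codimension $n$ foliations come from the complex
\[
WO_n=\rr[c_1,\dots,c_n]/(\text{weight}>n)\otimes E(u_1,u_3,\dots),\qquad du_i=c_i\quad(i\le n\text{ odd}),
\]
which computes $H^*(WSO_n)$ when $n$ is odd \cite{G}. The map (\ref{char}) factors through the universal map $H^*(WO_n)\to H^*(\Bc_n;\rr)$.

Without the truncation the cohomology would be $\rr[c_2,c_4,\dots]$, and the truncating ideal starts in degree $2n+2$. So $H^{\le 2n}(WO_n)$ is the truncated ring in the $p_i=c_{2i}$. Likewise $H^{2n+1}(WO_n)$ is the space of polynomials $\phi(c_1,\dots,c_n)$ of weight $n+1$ which vanish when the odd $c_i$ do. The corresponding class $\hat\phi$ is the transgression of $\phi$ from a metric connection to a Bott connection on the normal bundle $\nu$.

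\subsection{Foliated bundles}

Let $H$ be a Lie group and $Y$ an $H$-manifold. Consider the \'etale groupoid $\Xc_p(Y)$ whose objects are the germs of smooth maps $s:\rr^p\to Y$. An arrow $s\to s'$ is a pair of germs $(\varphi,g)$, with $\varphi$ a local diffeomorphism, $g$ a smooth map to $H$, and $s'\circ\varphi=gs$. For $p<0$ the groupoid is empty. It has the following universal property.

\medskip\noindent
(U) {\it An \'etale stack of dimension $p$, with a principal $H$-bundle and a section of the associated $Y$-bundle, has an \'etale map to $\Xc_p(Y)$ inducing these data, unique up to unique isomorphism.}
\medskip

\noindent Indeed one chooses charts and local trivializations, and two choices differ by exactly one arrow. All the diagrams below commute coherently because of (U).

Write $\Bc_p(Y)$ for the classifying space, and $\Bc_p[H]$ when $Y$ is a point. The latter classifies Haefliger structures of codimension $p$ with a {\it foliated} $H$-bundle, that is, one whose transition functions depend only on the transverse coordinates \cite{H}. One has $\Bc_p[1]=\Bc_p$ and $\Bc_p(H/H')\simeq\Bc_p[H']$.

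From now on $Y$ is a manifold acted on by $G=PSL_2(\rr)$, the main example being the circle $S=\rr\cup\{\infty\}$. Let $B$ be the stabilizer of $\infty$, let $T\cong\rr$ be that of $0$ and $\infty$, and let $K\cong\rr/\zz$ be the rotation group, which is simply transitive on $S$. We claim that
\begin{equation}\label{equiv}
\Bc_p[T]\to\Bc_p[B],\qquad \Bc_p[SL_2]\to\Bc_p[G],\qquad \Bc_p[SO_2]\to\Bc_p[K]
\end{equation}
are homology isomorphisms.

By Segal's theorem \cite[Prop.~1.3]{S}, extended to \'etale groupoids in \cite{Mo}, $\Bc_p[H]$ is the classifying space of a discrete category. Its objects are the open balls $U\subset\rr^p$, and an arrow $U\to U'$ is an embedding together with an element of $C^\infty(U,H)$. Thus $\Bc_p[H]$ is a homotopy colimit of the classifying spaces of the discrete groups $C^\infty(U,H)$, and it suffices to compare these groups. In the last two cases they differ by a central $\zz/2$. In the first case $C^\infty(U,B)=A\rtimes A_{>0}$ with $A=C^\infty(U)$, and the usual ``centre kills'' argument applies. The element $2\in A_{>0}$ acts on $H_j(A)=\Lambda^j_\qq A$ by $2^j$, but acts trivially on $H_*(A_{>0};H_j(A))$. These groups therefore vanish for $j>0$, which proves the claim.

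\subsection{Operations}

Let $F$ be a one-dimensional manifold, or \'etale stack, with an action of $H$. The associated bundle over the universal stack has dimension $p+1$ and carries the pullback of the $H$-bundle. Denoting its classifying space by $F\cdot\Bc_p[H]$, we get from (U) an {\it operation}
\[
F\cdot\Bc_p[H]\to\Bc_{p+1}[H].
\]
It is natural for equivariant \'etale maps $F\to F'$. So a finite diagram of such fibers also gives an operation, whose fiber is the homotopy colimit. Any number of operations commute canonically, since in any order the composite classifies the bundle with the product fiber. When the fiber $F$ is an oriented sphere, $Fw$ denotes the image of the Gysin transform of a homology class $w$.

The fiber $\rr$ with trivial action gives the stabilization $\tau:\Bc_p[H]\to\Bc_{p+1}[H]$. Every operation thus acts on the groups
\[
h_p[H]=H_*(\Bc_p[H],\Bc_{p-1}[H]),
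\]
and one has
\begin{equation}\label{tau}
\tau=0:\ h_p[H]\to h_{p+1}[H].
\end{equation}
This would be obvious if $\tau\tau$ were identified with itself by the identity. The canonical identification instead exchanges the two new coordinates. But the exchange has order two, so the resulting difference factors through $H_*(\Bc_{p-1}[H])\otimes H_1(\zz/2)=0$.

The next operation is a form of Reeb's turbulization. Let $A=\rr/\Lambda$ with $\Lambda=0$ or $\zz$. Let $L$ be the real line with the flow of a complete vector field vanishing on $L_-=(-\infty,0)$ and positive on $L_+=(0,\infty)$. Then $A$ acts on the quotient stack $L/\Lambda$. The bundle associated with a principal $A$-bundle $Q$ is the quotient of $Q\times L$ by the locally free diagonal action of $\rr$. Consider the equivariant \'etale maps
\begin{equation}\label{reeb}
A\cong L_+/\Lambda\longrightarrow L/\Lambda\longleftarrow L_-/\Lambda\longrightarrow L_-\cong\rr .
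\end{equation}
The first two are homotopy equivalences, and $A$ acts trivially on the last term. Hence {\it the operation with fiber $A$ is naturally homotopic to the projection followed by $\tau$}.

When $A$ is a circle, this homotopy extends the operation over a disc $C$ with boundary $A$, the homotopy colimit of (\ref{reeb}). All maps in (\ref{reeb}) preserve orientation, so the operation $C$ adds a trivial line to $\nu$.

\subsection{Conical singularities}

For the full group $G$ we fill in the circle $S$ formally. Given disjoint subsets $I,J\subset\{1,\dots,k\}$, let $\Xc_{I,J}$ be the bundle with fiber $S^I$ over $\Xc_{p-|I|-|J|}(Y)$. For $i\in I$ there are two maps
\[
\Xc_{I\setminus i,\,J}\longleftarrow \Xc_{I,J}\longrightarrow\Xc_{I\setminus i,\,J\cup i}.
\]
The left one is given by (U) and treats the $i$-th circle as a transverse direction. The right one projects this circle away. Let $\Bc^k_p(Y)$ be the homotopy colimit of the whole diagram. Separating the terms according to the position of the index $k$ gives
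\begin{equation}\label{push}
\Bc^k_p(Y)=\Bc^{k-1}_p(Y)\ \cup\ D\cdot\Bc^{k-1}_{p-1}(Y),\qquad \Bc^0_p(Y)=\Bc_p(Y),
\end{equation}
where $D$ is the cone on $S$. Thanks to the tautological section, the attaching map factors as
\begin{equation}\label{taut}
S\cdot\Bc^{k-1}_{p-1}(Y)\to\Bc^{k-1}_p(Y\times S)\to\Bc^{k-1}_p(Y).
\end{equation}

The operations of section 2.3 act term by term. Put $h^k_p(Y)=H_*(\Bc^k_p(Y),\Bc^k_{p-1}(Y))$, and again write $[H]$ for $(G/H)$. These groups have Mayer-Vietoris sequences for invariant open covers of $Y$, since such a cover induces an open cover of every term. By (\ref{push}) and the Thom isomorphism there is a long exact sequence
\begin{equation}\label{les}
\cdots\to h^{k-1}_p(Y)\to h^k_p(Y)\to h^{k-1}_{p-1}(Y)\to\cdots
\end{equation}
in which the second map has degree $-2$. Induction on $k$ and (\ref{equiv}) now give
\begin{equation}\label{TB}
h^k_p[T]\simeq h^k_p[B].
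\end{equation}

\section{Powers of the Euler class}

It is easy to find a $K$-bundle in codimension $m$ with $e^m\ne0$. We shall show that, as a $G$-bundle and modulo codimension $m-1$, it is homologous to a $T$-bundle. For odd $m$ a reflection then lowers the codimension.

\subsection{The diagonal subgroup}

The reflection $\sigma(x)=-x$ of $S$ commutes with $T$. We may therefore cone off the operation $S$ twice, once by the identity and once by $\sigma$. This gives an operation
\[
\Pi\cdot\Bc^{k-1}_{p-1}[T]\to\Bc^k_p[T],\qquad \Pi=D\cup_\sigma D\simeq S^2 .
\]
Since $\sigma$ reverses orientation, the two hemispheres count with the same sign, and the second map in (\ref{les}) sends $\Pi w$ to $2w$. Consequently
\begin{equation}\label{span}
h^k_p[T]=\text{image of }h^{k-1}_p[T]\ +\ \Pi\,h^{k-1}_{p-1}[T].
\end{equation}

Next take $T$ itself as a fiber. It is contractible, and a principal bundle is trivial over its own total space. We obtain a map $\Tr$ of degree zero, and we claim that
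\begin{equation}\label{tr}
\Tr=0:\ h^k_p[T]\to h^k_{p+1}[1]\qquad\text{for all }k,p.
\end{equation}
For $k=0$ the target records only the Haefliger structure. By (\ref{reeb}), $\Tr$ then amounts to forgetting the bundle and applying $\tau$, so it vanishes by (\ref{tau}). In general $\Tr$ commutes with the inclusion $\Bc^{k-1}\to\Bc^k$. It also commutes with $\Pi$, both composites having fiber $T\times\Pi$. So (\ref{tr}) follows from (\ref{span}) by induction on $k$.

\subsection{Removal of a singularity}

By (\ref{taut}), the disc bundle in (\ref{push}) can be mapped to the cone on $\Bc^{k-1}_p(Y\times S)$, its zero section going to the vertex. This defines a map to the homotopy cofiber,
\[
\Theta:\ \Bc^k_p(Y)\to\Bc^{k-1}_p(Y)\,/\,\Bc^{k-1}_p(Y\times S).
\]
It is natural in $Y$, commutes with $\tau$, and restricts to the quotient map on $\Bc^{k-1}_p(Y)$. Let $\bar h^k_p$ be the relative group of the map $S\to pt$, so that
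\begin{equation}\label{rel}
h^k_p[B]\to h^k_p[G]\to\bar h^k_p
\end{equation}
is exact. The central point of the proof is that
\begin{equation}\label{key}
\text{\it the composite }\ h^k_p[B]\to h^k_p[G]\stackrel{\Theta}{\longrightarrow}\bar h^{k-1}_p\ \text{\it is zero.}
\end{equation}
This is clear on classes coming from $h^{k-1}_p[T]$. By (\ref{TB}) and (\ref{span}) it remains to show that $\Theta\Pi w=0$ for $w\in h^{k-1}_{p-1}[T]$. We abbreviate $h=h^{k-1}_p$ and $\bar h=\bar h^{k-1}_p$.

Two equivariant maps $s,s':Y\to S$ define a map $\mu(s,s'):h(Y)\to\bar h$ of degree one, which sends a cycle $c$ to $(0,s_*c-s'_*c)$ in the mapping cone. It is natural in $Y$ and satisfies
\[
\mu(s,s')=\mu(s,s'')-\mu(s',s'').
\]
Take $Y=G/T\times S=G\times_TS$ and $s_\pm[g,x]=g(\pm x)$. By (\ref{taut}), $w$ gives a class $Sw\in h(Y)$. The sphere $\Pi$ is the suspension of $S$, and $\Theta$ cones off one hemisphere by means of $s_+$, the other by means of $s_-$. Therefore
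\begin{equation}\label{mu}
\Theta\Pi w=\pm\,\mu(s_+,s_-)(Sw).
\end{equation}

Cover $Y$ by $Y_0=G\times_T(S\setminus\infty)$ and $Y_\infty=G\times_T(S\setminus0)$. Their intersection consists of two copies of $G$, corresponding to the two half-lines, each a free orbit of $T$. By naturality, both components of the Mayer-Vietoris boundary of $Sw$ are $\pm\Tr\,w$, which is zero by (\ref{tr}). So $Sw$ is the sum of a class from $h(Y_0)$ and a class from $h(Y_\infty)$.

On $Y_0$ there is a third map $s_\infty[g,x]=g\infty$, everywhere distinct from $s_\pm$. The space of ordered pairs of distinct points of $S$ is $G/T$, so we get two equivariant maps
\[
f_\pm=(s_\pm,s_\infty):\ Y_0\to G/T.
\]
They have the same composite with the second projection $pr_2:G/T\to G/B$. By (\ref{TB}) they thus induce the same map on $h(Y_0)$. Hence, on $h(Y_0)$,
\[
\mu(s_+,s_-)=\mu(s_+,s_\infty)-\mu(s_-,s_\infty)=\mu(pr_1,pr_2)\circ(f_{+*}-f_{-*})=0 .
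\]
The same holds on $h(Y_\infty)$, with $0$ in place of $\infty$. So (\ref{mu}) vanishes and (\ref{key}) is established.

\subsection{Cycles for the rotation group}

Identify $S$ with $K$, so that the disc $C$ of section 2.3 has boundary $S$. We form two operations with fiber $S^2$. The first is
\[
\Omega\cdot\Bc^{k-1}_{p-1}[K]\to\Bc^k_p[K],\qquad \Omega=C\cup D .
\]
The second is
\[
\Psi\cdot\Bc_{p-1}[K]\to\Bc_p[K],\qquad \Psi=C\cup C,
\]
where we now change the $K$-bundle. We take the pulled back bundle over the first disc and the trivial bundle over the second, and identify them along $S$ by the tautological section.

Start from a point $z_0$ and put $z_{j+1}=\Psi z_j$, so that $z_j\in H_{2j}(\Bc_j[K])$. The Euler class of the new bundle is, up to sign, the Thom class $U$ of the first disc bundle, and $U^{j+1}=\pm Ue^j$. It follows that
\[
\langle e^j,z_j\rangle=\pm1 .
\]
Moreover $\nu$ is trivial on the tower of sphere bundles which carries $z_j$.

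Now fix $m$ and set
\[
y_k=\Omega^kz_{m-k}\in H_{2m}(\Bc^k_m[K]),\qquad 0\le k\le m .
\]
Since $G/K\times S=G$, the class $\Theta y_k$ lies in $H_{2m}(\Bc^{k-1}_m[K],\Bc^{k-1}_m[1])$. It is represented by the bundle with fiber $(C,S)\times\Omega^{k-1}$ over $z_{m-k}$, with the tautological trivialization on its boundary. Compare it with $y_{k-1}=\Omega^{k-1}\Psi z_{m-k}$. The part of $y_{k-1}$ over the first disc of $\Psi$ is the same relative cycle, and the part over the second disc lies in $\Bc^{k-1}_m[1]$. Thus
\begin{equation}\label{step}
\Theta y_k=\pm y_{k-1}\qquad\text{in }H_{2m}(\Bc^{k-1}_m[K],\Bc^{k-1}_m[1]).
\end{equation}

We claim that the image of $y_k$ in $h^k_m[G]$ comes from $h^k_m[B]$. For $k=m$ this holds because the bundle over $y_m=\Omega^mz_0$ is trivial. If it holds for $k$, then (\ref{key}) and (\ref{step}) show that $y_{k-1}$ vanishes in $\bar h^{k-1}_m$, and (\ref{rel}) gives the claim for $k-1$. Taking $k=0$ and using (\ref{TB}), we find that {\it the image of $z_m$ in $h_m[G]$ comes from $h_m[T]$}.

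Let $\epsilon$ be the automorphism of $G$ given by conjugation with $\sigma$. It is the identity on $T$, so $z=z_m-\epsilon z_m$ vanishes in $h_m[G]$. This means that the image of $z$ in $H_{2m}(\Bc_m[G])$ comes from $\Bc_{m-1}[G]$. On the other hand $\epsilon$ inverts $K$, so it changes the sign of $e$. For odd $m$ we get $\langle e^m,z\rangle=\pm2$. Lifting to $SL_2$ by (\ref{equiv}), we arrive at

\begin{theorem}
For every odd $m$ there are classes $z\in H_{2m}(\Bc_m[SO_2])$ and $\zeta\in H_{2m}(\Bc_{m-1}[SL_2])$ with the same image in $H_{2m}(\Bc_m[SL_2])$. On both of them $e^m$ is nonzero, while every other monomial in $e$ and the Pontrjagin classes of $\nu$ vanishes.
\end{theorem}

\section{Application to Gelfand-Fuchs classes}

\subsection{Pontrjagin classes}

Let $E$ be the plane bundle over $\Bc_p[SL_2]$. By (U) its total space maps to $\Bc_{p+2}$. The complement of the zero section is a principal $\rr$-bundle over the bundle $E^+$ of rays, which maps to $\Bc_{p+1}$. The homotopy (\ref{reeb}) then gives a map of pairs $(E,E\setminus0)\to(\Bc_{p+2},\Bc_{p+1})$. With the Thom isomorphism it yields a map of degree two,
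\[
\delta:\ H_*(\Bc_p[SL_2])\to h_{p+2}[1],
\]
which commutes with $\tau$. For $m=2l-1$, Theorem 1 and (\ref{tau}) show that $\delta z=\tau\delta\zeta=0$.

Over $\Bc_m[SO_2]$ the bundle $E^+$ is principal, so its map to $\Bc_{m+1}$ extends over the disc bundle with fiber $C$. Gluing this to $E$ we get an $S^2$-bundle mapping to $\Bc_{m+2}$. The Gysin transform of $z$ gives a class in $H_{4l}(\Bc_{m+2})$ whose relative image is $\delta z=0$. It is therefore equal to $\tau\pi_l$ for some
\[
\pi_l\in H_{4l}(\Bc_{2l}).
\]

The Pontrjagin numbers of $\pi_l$ can be read on the $S^2$-bundle. There the normal bundle is the sum of $\nu$ and an oriented vertical plane bundle. The radial field of $E$ extends to a section of the latter, first along $L$ and then along the line added by $\tau$. This section vanishes only on the zero section of $E$, transversally. So the vertical Euler class is the Thom class $U$, and $U^{2l}=Ue^m$ has a nonzero integral.

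By Theorem 1 the classes of $\nu$ do not contribute. Hence the image of $\pi_l$ in $H_*(BO)$ is a nonzero multiple of the class $\gamma_l$ of $\mathbb{CP}^{2l}\subset BSO_2$. Now $H_*(BO)=\qq[\gamma_1,\gamma_2,\dots]$ under the Whitney sum, and codimensions add under products. So a monomial $\gamma_{l_1}\cdots\gamma_{l_r}$ of degree at most $2n$ is realized by a multiple of $\pi_{l_1}\times\dots\times\pi_{l_r}$, in codimension at most $n$. Thus $H_j(\Bc_n)\to H_j(BO)$ is onto for $j\le2n$. In these degrees $BO_n$ and $BO$ have the same real cohomology. Together with Bott's vanishing theorem this gives

\begin{theorem}
For every $n$, the map $H^j(BO_n;\rr)\to H^j(\Bc_n;\rr)$ is injective for $j\le2n$ and zero for $j>2n$.
\end{theorem}

\subsection{Secondary classes of degree $2n+1$}

Let $n$ be odd and let $\phi$ be as in section 2.1. We evaluate $\hat\phi$ on sphere bundles, following the method of \cite{He}. The sign $\doteq$ means equality up to a nonzero factor.

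By Thom's theorem, nonzero multiples of $\zeta$ (for $m=2k+1$) and of $\pi_l$ are carried by closed oriented manifolds $Z_k$ and $P_l$. Their Haefliger structures, of codimensions $2k$ and $2l$, may be taken smooth. Choose $q\ge1$ and integers $k_1,\dots,k_q\ge0$, $l_j\ge1$ with
\begin{equation}\label{sum}
\sum_i(2k_i+2)+\sum_j2l_j=n+1 .
\end{equation}
The product $Z=\prod Z_{k_i}\times\prod P_{l_j}$ has codimension $p=n+1-2q$ and dimension $2p+2q$. It carries the foliated bundle $E=E_1\oplus\dots\oplus E_q$. Let $R_i$ be the radial field of $E_i$, and put $V=\sum\lambda_iR_i$ with $\lambda_i>0$. The quotient $N$ of $E\setminus0$ by the flow of $V$ is a closed oriented manifold of dimension $2n+1$, with a Haefliger structure of codimension $n$.

Let $\Ic_Z\subset\Ic_N$ be the differential ideals generated by the differentials of the transverse coordinates of $Z$ and of $N$. Then $\Ic_Z^{p+1}=0$ and $\Ic_N^{n+1}=0$. A Bott connection is one whose matrix in foliated frames lies in the relevant ideal. Its Chern forms of weight $j$ lie in the $j$-th power of the ideal, and so do the transgressions between two Bott connections.

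The class $\hat\phi$ makes sense for any foliated vector bundle over $N$. It is unchanged by adding a trivial line. It is also unchanged by splitting an extension, as one sees with block triangular connections. We may therefore replace the normal bundle of $N$ by $\nu_Z\oplus E'$, where
\[
E'=\bigoplus_i E_i\otimes\ell^{\lambda_i}
\]
is the vertical tangent bundle of $E\setminus0$ pushed down to $N$. Here $\ell$ is the foliated line bundle associated with the principal $\rr$-bundle $E\setminus0\to N$.

Trivialize $\ell$ smoothly, let $\omega$ be a Bott connection form on it, and put $t=d\omega$. Choose Bott connections on $\nu_Z$ and on the $SL_2$-bundles $E_i$ over $Z$. The Chern form $\phi(\nu_Z\oplus E')$ is then a polynomial $f(t)$ with coefficients from $Z$. We transgress first on $\nu_Z$ and the $E_i$, and then on $\ell$. The first step contributes nothing, because $\dim Z<2n+1$. Hence
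\[
\hat\phi=\omega\,\psi(t),\qquad \psi(t)=(f(t)-f(0))/t .
\]

Write $c_2(E_i)=-x_i^2$. The top Chern form of $E'$ is $\Delta(t)=\prod(\lambda_i^2t^2-x_i^2)$. Since $V$ is a nowhere zero foliated section of $E'$, it is parallel for some other Bott connection. So $\Delta=d\alpha$ with $\alpha\in\Ic_N^{2q}$. For any polynomial $g$ of weight $n-2q$ in our Chern forms,
\[
\int_N\omega\,g\,\Delta=\int_N t\,g\,\alpha=0 .
\]
We may thus replace $\psi$ by its remainder $\sum_{j<2q}a_jt^j$ modulo $\Delta$. As $a_j\in\Ic_Z^{n-j}$, only $a=a_{2q-1}\in\Ic_Z^p$ survives. Up to the factor $\prod\lambda_i^2$, it is the constant term of $f/\Delta$ expanded at $t=\infty$. In other words it is the part of weight $p$ of $f(1)/\Delta(1)$.

It remains to integrate $\omega\,t^{2q-1}$ along the fibers, modulo $\Ic_Z$. Choose metrics of determinant one on the $E_i$, with squared norms $\rho_i$. Identify $N$ with $\{\rho=1\}$, where $\rho=\sum\rho_i$. Let $\theta$ be the derivative of $\rho$ along $Z$ in a foliated trivialization; it is well defined modulo $\Ic_Z$. If $u$ is a local function of the fiber coordinates with $Vu=1$, then $0=d\rho\equiv\theta+(V\rho)\,du$ modulo $\Ic_N$. So we may take $\omega\equiv\pm\theta/V\rho$ modulo $\Ic_Z$. For $R=\sum R_i$ one has $i_Rd\theta=2\theta$, whence
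\[
\omega\,t^{2q-1}\equiv\frac{\theta\,(d\theta)^{2q-1}}{(V\rho)^{2q}}=\frac{i_R(d\theta)^{2q}}{4q\,(V\rho)^{2q}} .
\]
Locally a metric is a map $x+iy$ to the hyperbolic plane, with $\rho_i=((v_1-xv_2)^2+y^2v_2^2)/y$. At $(x,y)=(0,1)$ the corresponding term of $\theta$ is $\theta_i=-2v_1v_2\,dx+(v_2^2-v_1^2)\,dy$. By invariance under $SL_2$,
\[
(d\theta_i)^2\doteq\rho_i\,dv_1dv_2\,\frac{dx\,dy}{y^2}.
\]
The integrand therefore has constant sign along the fibers, and its integral is a nonzero constant times the product of the hyperbolic area forms. Modulo $\Ic_Z$ these are nonzero multiples of the Euler forms $e_i$ of the $E_i$. We obtain the residue formula
\begin{equation}\label{res}
\int_N\hat\phi\ \doteq\ \int_Z e_1\cdots e_q\,\frac{f(1)}{\Delta(1)} .
\end{equation}

To exploit it, introduce the series $b(x)=1+b_1x+b_2x^2+\cdots$, with $b_i$ of weight $i$. The coefficients of the product $\prod b(\xi)$ over the Chern roots $\xi$ are the monomial symmetric functions. So $\phi=\phi^\vee(\prod b(\xi))$ for a unique linear form $\phi^\vee$ on $\rr[b_1,b_2,\dots]$, supported in weight $n+1$. Put
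\[
b(\lambda+x)\,b(\lambda-x)=\sum_{j,d}\beta_{j,d}\,x^{2j}\lambda^{d-2j},\qquad r_{k,d}=\sum_{j\le k}\beta_{j,d}.
\]
The coefficient of $x^{2k}$ in $b(\lambda+x)b(\lambda-x)/(\lambda^2-x^2)$ is then $\sum_dr_{k,d}\lambda^{d-2k-2}$. The characteristic numbers of $Z_k$ and $P_l$ are known from Theorem 1 and section 4.1, and (\ref{res}) becomes
\[
\int_N\hat\phi\ \doteq\ \phi^\vee\Big(\prod_i\Big(\sum_dr_{k_i,d}\,\lambda_i^{d-2k_i-2}\Big)\prod_j\beta_{l_j,2l_j}\Big).
\]

Suppose that $\hat\phi=0$ in $H^{2n+1}(\Bc_n;\rr)$. Since the $\lambda_i>0$ are arbitrary, $\phi^\vee$ kills
\begin{equation}\label{prod}
\prod_ir_{k_i,d_i}\prod_j\beta_{l_j,2l_j}
\end{equation}
whenever (\ref{sum}) holds. This is also true for $q=0$, because $\phi$ vanishes on roots occurring in opposite pairs. By inserting factors $r_{0,0}=1$ to achieve (\ref{sum}), we see that $\phi^\vee$ kills every product (\ref{prod}) of weight $n+1$ in which each $d_i$ is even and $d_i\ge2k_i+2$.

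For even $d$, the $r_{k,d}$ with $k<d/2$, together with $\beta_{d/2,d}$, span all the $\beta_{j,d}$. These in turn span all the products $b_ib_{d-i}$, where $b_0=1$, because the forms $(\lambda+x)^i(\lambda-x)^{d-i}$ are linearly independent. Finally $n+1$ is even, and every monomial of even weight is a product of terms $b_ib_{d-i}$ with $d$ even. Hence $\phi^\vee=0$. Combining this with Theorem 2 we conclude:

\begin{theorem}
For odd $n$, the map $H^j(WSO_n)\to H^j(\Bc_n;\rr)$ is injective for all $j\le2n+1$.
\end{theorem}

\subsection{Link with crossed products}

By transfer, Theorems 2 and 3 remain true on the transversely oriented double cover $\Bc_n^+$. Segal \cite[Prop.~1.3 and 3.1]{S} proved that $M_\Gamma\to\Bc_n^+$ is a homology isomorphism for $M=\rr^n$ and $\Gamma=\Diff^+(\rr^n)$ with the discrete topology. Only finitely many cycles are needed, so they come from a finitely generated subgroup.

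For odd $n$, a Pontrjagin monomial of degree $\le2n$ has degree $\le2(n-1)$, and is already detected on $X=\rr^{n-1}$. The group $\Diff(S^1,X)$ of loops of diffeomorphisms contains the constant loops, and we may restrict to one fiber of $S^1\times X\to S^1$. This yields

\begin{theorem}
i) For every $n$ there is a finitely generated group $\Gamma\subset\Diff^+(M)$, with $M=\rr^n$, such that $\rr[p_1,p_2,\dots]_{trunc}$ injects into $H^*(M_\Gamma)$. For odd $n$ one can choose $\Gamma$ so that (\ref{char}) is injective in all degrees $\le2n+1$.

ii) For odd $n$ and $M=S^1\times\rr^{n-1}$, the ring $\rr[p_1,p_2,\dots]_{trunc}$ injects into $H^*(M_\Gamma)$ for some finitely generated orientation-preserving group $\Gamma\subset\Diff(S^1,\rr^{n-1})$, and for every larger one.
\end{theorem}

Let $P$ be the bundle of metrics over $M$. Connes' map $H^*(M_\Gamma)\to HC^*_{per}(C_c^\infty(P)\rtimes\Gamma)$ is injective \cite[III.2.$\delta$]{C}. So for these groups the cyclic cocycles attached to the Pontrjagin monomials of degree $\le 2n$ are linearly independent.

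For $n=3$, Theorem 4 recovers $p_1\ne0$ without using the example of \cite[\S4.3]{P}. That example needs a correction, since the metric $dz\,d\bar z$ used there is singular at $\infty$. The loops $z\mapsto e^{itn_j}/z$ consist of rotations of the round sphere. For the group they generate, the equivariant tangent bundle is stably a rank three bundle whose transition functions depend only on $t$. Bott's argument in codimension one then gives $p_1=0$.

\end{document}
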